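# Sum-of-Squares Cannot Cross the Kesten–Stigum Threshold in Graphs and Hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Community recovery asks for the hidden classes of $n$ data points, given noisy measurements on pairs or larger groups. With linearly many measurements, efficient methods are predicted to stop at the Kesten–Stigum threshold, even where exhaustive search goes much further. We prove this prediction for refutation at every fixed level of the sum-of-squares hierarchy. At or below the threshold, the hierarchy cannot rule out communities in a purely random instance. This holds for any number of communities, any hyperedge size, and any finite measurement model in which degrees are uninformative. To our knowledge, lower bounds reaching the threshold were previously available only at the first level. For homogeneity measurements on $d$ nodes, we obtain a gap of order at least $2^d/d^2$ between exhaustive search and sum-of-squares. We also show that, up to rounding an eigenvalue, no fixed level improves the spectral bounds on cuts and independent sets in random regular graphs. All results follow from one deterministic construction on graphs of large girth.

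## I. Introduction

Many clustering tasks give access to data points only through measurements on small groups of them. Two questions then arise: how many measurements determine the communities, and how many an efficient algorithm needs. For pairwise measurements, the standard settings are the stochastic block model (SBM) and the censored block model.

Ahn, Lee and Suh [1] studied a hypergraph version, the generalized censored block model (GCBM). They found the information-theoretic limits of exact recovery for homogeneity and parity measurements. They closed by asking about the computational gap for parity, as a way to understand information–computation gaps more broadly.

There is a general prediction for where such gaps lie [2]–[4]. Each sparse model has a *Kesten–Stigum (KS) parameter* $\tau$, and efficient detection should be possible for $\tau>1$ and impossible for $\tau<1$. Parity on three or more nodes is the extreme case $\tau=0$. The algorithmic half of the prediction is known [4].

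We address the other half for the sum-of-squares (SoS) hierarchy of semidefinite programs, whose fixed levels have polynomial size. Strong SoS lower bounds are known when $\tau=0$. They rely on each measurement leaving any two of its nodes independent. When $\tau>0$, correlations travel along arbitrarily long paths, and a proof that loses a constant factor per step misses the threshold.

### A. Main contributions

- **Block models.** If $\tau\le1$, no fixed level of SoS refutes the existence of communities with the planted local statistics in a random instance (Theorem 1).
- **Regular graphs.** No fixed level rules out an approximate equitable partition whose nontrivial eigenvalues lie in the Ramanujan interval (Theorem 2). For infinitely many degrees, this determines the limiting SoS values of maximum cut and maximum independent set.
- **Large girth.** On every bounded-degree graph of large girth, a Markov field satisfying the KS condition is locally approximated by a pseudo-expectation of any prescribed level (Theorem 3).

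**Table I. Summary of lower bounds.**

| Problem | Earlier work | This paper |
|---|---|---|
| Block models up to the KS threshold | level 1, regular graphs [9], [10] | every fixed level, graphs and hypergraphs |
| Lifts of Ramanujan graphs | level 1 [11] | every fixed level |
| Spectral bound for cuts | level 1 [19]; level 2 for large degree [20] | every fixed level |
| Spectral bound for independent sets | level $D$, up to a factor $\mathrm{poly}(D)$ [22] | every fixed level, with the leading constant |

These are lower bounds against a proof system, and so are evidence of hardness rather than a proof of it. The level is arbitrary but fixed.

### B. Related work

*1) The $d=2$ case:* Decelle et al. [2] conjectured the computational role of the KS threshold. Efficient algorithms reach it [5], [6], and inefficient ones can cross it [6]. Evidence of hardness from low-degree polynomials appears in [7], [8], [10]. Such bounds are not known to imply SoS lower bounds.

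The closest work is by Banks, Mohanty and Raghavendra [9], who introduced the local statistics hierarchy. Our formulation follows their idea. They showed that pseudo-expectations of degree two, which is level 1 here, detect above the threshold, and that they fail below it in the regular model. The lower bounds for that hierarchy in [10], [11] also have degree two in the community variables.

*2) The hypergraph case:* Angelini et al. [3] predicted the threshold for the hypergraph SBM, and Stephan and Zhu [12] reached it with a spectral method. Liu, Mohanty and Raghavendra [4] gave algorithms above the threshold for general measurements. Information-theoretic tightness of the KS bound is studied in [13], [14].

*3) The parity measurement case:* SoS lower bounds for parity are due to Grigoriev [15] and Schoenebeck [16], and extend to pairwise uniform constraints [17]. See [18] for recent work on the tradeoff between time and samples. For $\tau=0$, the bounds of [15]–[17] are quantitatively much stronger than ours. Our contribution is the range $0<\tau\le1$.

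*4) Certification on random graphs:* For cuts in sparse random graphs, level 1 is treated in [19] and level 2 in [20]. Higher levels are understood for the dense Sherrington–Kirkpatrick model [21]. For independent sets in Erdős–Rényi graphs of large constant average degree $k$, Kothari, Potechin and Xu [22] prove a level-$D$ bound of order $n/(\sqrt k D^4)$.

*5) Techniques:* Starting from the moments of the planted model is the idea of pseudo-calibration [23]. Our norm estimate on trees adapts the proof of Haagerup's inequality [24]. Splitting monomials into distant clusters is modeled on localization for many-body Schrödinger operators [25]. The step we believe to be new is a small Gaussian perturbation of the cumulants, which restores positivity without any information on the spectrum of the graph.

### C. Paper organization

Sec. II defines the models, and Sec. III states the results. Secs. IV and V deduce Theorems 1 and 2 from Theorem 3, which is proved in Sec. VI. Sec. VII lists open problems. Two lemmas are proved in the Appendix.

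### D. Notations

We write $[n]=\{1,\dots,n\}$, and "w.h.p." means with probability tending to one. Logarithms are natural, and $\mathsf D_{\sf KL}$ is the divergence between Bernoulli laws. The $\chi^2$-divergence of the law of $(X,Y)$ from the product of its marginals is $\chi^2(X;Y)$. It obeys the data-processing inequality. The *Schur test* bounds an operator norm by the geometric mean of the largest absolute row and column sums.

A function on a product of finite sets has *degree at most $D$* if it is a sum of functions of at most $D$ coordinates each. A *level-$D$ pseudo-expectation* is a linear functional $\tilde{\mathbb E}$ with $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}f^2\ge0$ whenever $\deg f\le D$. This is often called degree $2D$. On such functions, $\|f\|_*=(\tilde{\mathbb E}f^2)^{1/2}$ satisfies the Cauchy–Schwarz inequality.

## II. Block models and sum-of-squares refutations

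Fix $q,d\ge2$, a positive prior $\pi$ on $[q]$, and a finite set of outcomes $y$. Each outcome has a weight function $w_y:[q]^d\to[0,\infty)$ with mean $\bar w_y>0$ under $\pi^{\otimes d}$. Put $\psi_y=w_y/\bar w_y$. We assume that the model is *balanced*:
$$\mathbb E_{\pi^{\otimes d}}[\psi_y(X)\mid X_i]=1\qquad\text{for all }i,y.$$
Otherwise, counting the measurements at a node already gives information on its community.

In the *planted model*, the communities $X_1,\dots,X_n$ are independent with law $\pi$. For each ordered $d$-tuple $E$ of distinct nodes and each $y$, the measurement $(E,y)$ is present independently with probability $w_y(X_E)/n^{d-1}$. In the *null model*, this probability is $\bar w_y/n^{d-1}$. The observed labelled hypergraph is $G$.

Both models look locally like a random hypertree $\mathbf T$ with root $o$. For each $(y,i)$, every node has $\mathrm{Poisson}(\bar w_y)$ child measurements with outcome $y$, in which it occupies position $i$ and the other nodes are new. Given $\mathbf T$, the communities on any finite connected part have law
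$$\prod_v\pi(x_v)\prod_{(E,y)}\psi_y(x_E).\tag{1}$$

**Fact 1.** *In either model, the average over nodes of a bounded function of the radius-$r$ neighborhood converges in probability to its mean on $\mathbf T$. In the planted model, the function may also depend on the communities.*

This is the standard local limit. Exploring from two random nodes gives asymptotically independent branching processes, and balance makes the offspring counts independent of the communities.

Let $\phi$ be a column vector whose entries form an orthonormal basis of the mean-zero functions in $L^2(\pi)$. Define
$$T_y^{ij}=\mathbb E_{\pi^{\otimes d}}\big[\psi_y(X)\phi(X_i)\phi(X_j)^{\top}\big],\qquad \mathcal L(\Sigma)=\sum_y\bar w_y\sum_{i\ne j}T^{ij}_y\,\Sigma\,(T^{ij}_y)^{\top}.$$
The *KS parameter* $\tau$ is the spectral radius of $\mathcal L$. Covariance matrices multiply along paths. Hence, with $\chi^2$ computed given $\mathbf T$,
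$$\tau_j:=\mathbb E\sum_{u:\,\mathrm{dist}(o,u)=j}\chi^2(X_o;X_u)=\operatorname{tr}\mathcal L^j(I),\qquad \limsup_j\tau_j^{1/j}\le\tau.\tag{2}$$

A *local test* is a function $h(G,v,x)\in[-1,1]$ of the isomorphism type of the radius-$r$ neighborhood of $v$, decorated by an assignment $x\in[q]^n$. It must vanish when that neighborhood has more than $s$ nodes and measurements in total. Here $r$ and $s$ are arbitrary constants. Put
$$S_h(x)=\frac1n\sum_vh(G,v,x),\qquad \bar h=\mathbb E\,h(\mathbf T,o,X).$$
For a finite family $\mathcal H$ of tests and $\epsilon>0$, consider the constraints
$$\epsilon\pm\big(S_h(x)-\bar h\big)\ge0,\qquad h\in\mathcal H.\tag{3}$$
To any fixed accuracy, they can prescribe the community sizes, the numbers of measurements of each type, and the frequencies of larger patterns.

A *level-$D$ refutation* is an identity $-1=\sum_i P_if_i^2$ on $[q]^n$, where $\deg f_i\le D$ and each $P_i$ is a product of at most $D$ left-hand sides of (3). The empty product is allowed. Finding a refutation is a semidefinite feasibility problem of polynomial size. By Fact 1, a planted instance satisfies (3) w.h.p., so it has no refutation. The method therefore detects communities if it refutes null instances w.h.p.

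### A. Relevant examples

*1) Stochastic block models:* A single outcome gives the graph and hypergraph SBMs. For graphs, $\tau$ is the mean degree times the square of the largest nontrivial eigenvalue, in absolute value, of the community transition matrix.

*2) The GCBM:* Suppose that each $d$-set is sampled with probability $p$ and observed through a channel $W$. Let $m=p\binom nd$, with $m/n$ fixed. After each hyperedge is ordered at random, Fact 1 holds with $w_y=(m/n)W(y\mid\cdot)$, and our proofs apply unchanged. The models of [1] have $q=2$ and flip either the homogeneity indicator or the parity with probability $\theta<1/2$. Both are balanced under the uniform prior.

## III. Main results

### A. The block model case

**Theorem 1.** *Suppose that $\tau\le1$. Fix a finite family $\mathcal H$ of local tests, $\epsilon>0$ and $D$. Under the null model, w.h.p. the system (3) has no level-$D$ refutation.*

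*Proof:* See Sec. IV. ∎

Above this threshold, polynomial-time detection is possible [4], and for graphs it is achieved by a level-1 program with local statistics [9]. Below it, the system may be unsatisfiable by a wide margin.

**Corollary 1.** *Consider the null model for homogeneity measurements, and put $\bar\theta=\theta+(1-2\theta)2^{1-d}$. If*
$$\frac mn\le\frac{4^{d-1}\,\bar\theta(1-\bar\theta)}{d(d-1)(1-2\theta)^2},$$
*then, for any fixed $\mathcal H$, $\epsilon$ and $D$, w.h.p. (3) has no level-$D$ refutation. If*
$$\frac mn>\frac{2^{d-1}\log2}{\mathsf D_{\sf KL}(1-\theta\,\|\,\bar\theta)},$$
*then, for suitable $\mathcal H$ and $\epsilon$, w.h.p. (3) has no solution.*

For fixed $\theta\in(0,1/2)$, the ratio of the two bounds has order $2^d/d^2$. Ahn, Lee and Suh report an efficient algorithm that attains the exact-recovery limit for this measurement. Corollary 1 shows that a large gap appears in the same model when the number of samples is linear.

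### B. The regular graph case

Let $Q$ be a $q\times q$ matrix of nonnegative integers with row sums $k\ge3$, such that $\pi_iQ_{ij}=\pi_jQ_{ji}$. A node $v$ *obeys* $Q$ under $x$ if it has exactly $Q_{x_vj}$ neighbors in class $j$ for every $j$.

**Theorem 2.** *Suppose that the eigenvalues of $Q$ on $\pi$-mean-zero functions have absolute value at most $2\sqrt{k-1}$. Let $G_n$ be $k$-regular graphs on $n$ nodes with $o(n)$ cycles of each fixed length. Fix $D$ and $\epsilon>0$. For all large $n$, there is a level-$D$ pseudo-expectation on $[q]^n$ under which*

- *the expected fraction of nodes that obey $Q$ is at least $1-\epsilon$;*
- *the expected fraction of nodes in each class $i$ is within $\epsilon$ of $\pi_i$.*

*Proof:* See Sec. V. ∎

This applies w.h.p. to random regular graphs. Taking $Q$ to be the adjacency matrix of a connected non-bipartite Ramanujan graph gives the lifts studied in [11].

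For the next statement, put $\lambda=2\sqrt{k-1}$. By Friedman's theorem [26], the least eigenvalue of a random $k$-regular graph is at least $-\lambda-o(1)$ w.h.p. Level 1 therefore certifies the usual spectral bounds, up to $o(1)$. An independent set contains at most a fraction $\lambda/(k+\lambda)$ of the nodes, and a cut contains at most a fraction $\frac12+\frac{\lambda}{2k}$ of the edges.

**Corollary 2.** *Let $b=\lfloor\lambda\rfloor$, and let $b'$ be the largest integer at most $\lambda$ with the parity of $k$. On a random $k$-regular graph, the SoS relaxations of any fixed level have, w.h.p., normalized values at least*
$$\frac b{k+b}-o(1)\quad\text{for independent set},\qquad \frac12+\frac{b'}{2k}-o(1)\quad\text{for maximum cut}.$$

If $k-1$ is an odd square, both bounds equal the spectral ones. For example, when $k=10$, every fixed level has limiting values exactly $3/8$ and $4/5$.

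### C. The large-girth case

A *specification* on a finite graph $\Gamma=(V,\mathcal E)$ gives each vertex a law $p_v$ on a finite state space, and each edge a coupling $p_{uv}$ of $p_u$ and $p_v$. It is *$\Delta$-bounded* if all degrees are at most $\Delta$ and every state has probability at least $1/\Delta$.

On each subtree, a specification defines the Markov law
$$\mu=\prod_vp_v\prod_{uv}\frac{p_{uv}}{p_up_v}.$$
These laws are consistent under restriction. If the girth exceeds $4\ell$, each ball $B(v,\ell)$ is a tree and contains the unique shortest paths between its vertices. For $\mathrm{dist}(u,v)\le2\ell$, let $\chi^2(u,v)$ be the $\chi^2$-information between the states at $u$ and $v$, computed on the shortest path.

**Theorem 3.** *Fix $\Delta,D,r$, $\epsilon>0$, and positive numbers $b_j$ with $\limsup b_j^{1/j}\le1$. There are constants $\ell\ge r$ and $C$ with the following property. Suppose that a $\Delta$-bounded specification on a graph of girth greater than $4\ell$ satisfies*
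$$\sum_{u:\,\mathrm{dist}(u,v)=j}\chi^2(u,v)\le b_j\qquad(v\in V,\ 1\le j\le2\ell).\tag{4}$$
*Then there is a level-$D$ pseudo-expectation such that, for all functions $h_v$ of the states in $B(v,r)$ with $|h_v|\le1$:*

*(a) $|\tilde{\mathbb E}h_v-\mu(h_v)|\le\epsilon$ for every $v$;*

*(b) if $Z=\sum_v(h_v-\tilde{\mathbb E}h_v)$ and $\deg f,\deg f'\le D$, then $|\tilde{\mathbb E}[Zff']|\le C|V|^{1/2}\|f\|_*\|f'\|_*$.*

*Proof:* See Sec. VI. ∎

No randomness or expansion of the graph is assumed.

## IV. Proof of Theorem 1

### A. Pruning the hypergraph

Let $r$ and $s$ bound the parameters of all tests in $\mathcal H$, and put $\epsilon'=\epsilon/10$. Given constants $K$ and $\ell$, call a node $v$ *bad* if one of the following holds:

- it lies in more than $K$ measurements;
- its radius-$2\ell$ neighborhood is not a hypertree;
- under (1), $\sum_{u:\,\mathrm{dist}(u,v)=j}\chi^2(X_v;X_u)>Kj^2(1+\tau_j)$ for some $1\le j\le\ell$.

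By Fact 1 and Markov's inequality, the limiting probability of being bad is $O(1/K)$, uniformly in $\ell$. Let $\mathcal B$ be the set of nodes within distance $r$ of a bad node. Radius-$r$ neighborhoods have sizes with bounded second moment, so Cauchy–Schwarz gives $\limsup\mathbb E|\mathcal B|/n=O(K^{-1/2})$. By Fact 1, $|\mathcal B|/n$ concentrates. We can thus fix $K$ so that, for every fixed $\ell$, w.h.p. $|\mathcal B|\le\epsilon'n$.

Let $\Gamma$ be the bipartite incidence graph between all nodes and the measurements containing no bad node. It has $O(n)$ vertices and girth greater than $4\ell$. Give each node the law $\pi$. Give a measurement with outcome $y$ the law $\psi_y\pi^{\otimes d}$ on its support, and couple it to its $i$th node through its $i$th coordinate. By balance, this is a specification, and its Markov laws agree with (1). It is $\Delta$-bounded for some $\Delta$ independent of $\ell$.

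Consider a path of length $j\ge4$ in $\Gamma$. By data processing, the $\chi^2$-information between its ends is at most that between its first and last nodes. Since degrees are bounded, (4) holds with
$$b_j=C'\sum_{i=1}^ji^2(1+\tau_i),$$
where $C'$ is independent of $\ell$ and large enough to cover $j\le3$. By (2), $\limsup b_j^{1/j}\le1$. Apply Theorem 3 with level $D+2Ds$, radius $2r$ and accuracy $\epsilon'$. This fixes $\ell$ and provides $\tilde{\mathbb E}$.

### B. Excluding a refutation

Let $S'_h=\frac1n\sum_{v\notin\mathcal B}h(G,v,x)$ and $Z_h=S'_h-\tilde{\mathbb E}S'_h$. The neighborhood of each $v\notin\mathcal B$ is intact in $\Gamma$. Part (a) and Fact 1 therefore give $|\tilde{\mathbb E}S'_h-\bar h|\le3\epsilon'$ w.h.p. Each constraint can then be written as
$$\epsilon\pm(S_h-\bar h)=(e\pm Z_h)+\frac1n\sum_{v\in\mathcal B}\big(1\pm h(G,v,x)\big),$$
for a number $e\in[\epsilon/2,2\epsilon]$. Each summand on the right is the square of a function of at most $s$ coordinates. Hence a refutation would express $-1$ as a sum of terms
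$$f^2\prod_{i=1}^j(e_i\pm Z_{h_i}),\qquad j\le D,\quad\deg f\le D+Ds.\tag{5}$$

Part (b), with $f'=Z_hf$, gives $\|Z_hf\|_*=O(n^{-1/2})\|f\|_*$ whenever $\deg f+s\le D+2Ds$. Expand the product in (5), iterate this bound, and apply Cauchy–Schwarz. The pseudo-expectation of (5) is
$$\Big(\prod_ie_i+O(n^{-1/2})\Big)\|f\|_*^2,$$
uniformly in $f$. For large $n$ this is nonnegative, which contradicts $\tilde{\mathbb E}(-1)=-1$. ∎

### C. Proof of Corollary 1

Put $a=(1-2\theta)2^{1-d}$. With $\phi=\pm1$, we have $T_1^{ij}=a/\bar\theta$ and $T_0^{ij}=-a/(1-\bar\theta)$. Thus
$$\tau=\frac mn\cdot\frac{d(d-1)a^2}{\bar\theta(1-\bar\theta)},$$
and the first claim follows from Theorem 1.

For the second, use normalized tests that count the measurements at a node which are homogeneous under $x$ and have a given outcome. Fix $\zeta>0$. If $s$ is large and $\epsilon$ is small, then w.h.p. every solution makes at least $(2^{1-d}-\zeta)m$ hyperedges homogeneous, and at least a fraction $1-\theta-\zeta$ of these have outcome $1$. Given the hyperedges, the null outcomes are independent $\mathrm{Bern}(\bar\theta)$ variables. For small $\zeta$, the Chernoff bound and a union bound over the $2^n$ assignments exclude all solutions. ∎

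## V. Proof of Theorem 2

Let a state at $v$ assign classes to $v$ and its neighbors so that $v$ obeys $Q$. To define $p_v$, draw the class of $v$ from $\pi$ and arrange the required classes uniformly among the neighbors. For an edge $uv$, both $p_u$ and $p_v$ give the pair of classes at $(u,v)$ the law $\pi_iQ_{ij}/k$. Couple the two states so that they agree on this pair and are conditionally independent given it.

Along a path, the successive pairs form a stationary Markov chain. Its transition operator is $N/(k-1)$, where
$$(NF)(i,j)=\sum_lQ_{jl}F(j,l)-F(j,i).$$
The functions of the form $f(i)+g(j)$ form an invariant subspace, on which $N$ acts by
$$(f,g)\mapsto\big(-g,\ (k-1)f+Qg\big).$$
For mean-zero $f$ and $g$, the eigenvalues $z$ of this map solve $z^2-\lambda'z+k-1=0$, where $\lambda'$ is a nontrivial eigenvalue of $Q$. Since $\lambda'$ is real and $|\lambda'|\le2\sqrt{k-1}$, we get $|z|=\sqrt{k-1}$. Modulo the subspace, $N$ acts by $F(i,j)\mapsto-F(j,i)$, with eigenvalues $\pm1$.

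The chain thus has spectral radius at most $(k-1)^{-1/2}$ on mean-zero functions. By data processing, the ends of a path of length $j$ have $\chi^2$-information at most $Cj^C(k-1)^{-j}$. At most $k(k-1)^{j-1}$ nodes lie at distance $j$ from a given node, so (4) holds with polynomially growing $b_j$.

Take $\ell$ from Theorem 3 with $r=1$ and accuracy $\epsilon/2$. Delete the $o(n)$ edges on cycles of length at most $4\ell$, and apply that theorem. Let $x_v$ be the class that the state at $v$ assigns to $v$. If $v$ lost no edge, then under $\mu$ it obeys $Q$ surely and $x_v$ has law $\pi$. Part (a) completes the proof. ∎

*Proof of Corollary 2:* Use the matrices
$$\begin{pmatrix}0&k\\ b&k-b\end{pmatrix},\qquad\frac12\begin{pmatrix}k-b'&k+b'\\ k+b'&k-b'\end{pmatrix},$$
whose nontrivial eigenvalues are $-b$ and $-b'$. Apply Theorem 2 at level $D(k+1)$. Every nonnegative function on a closed neighborhood is then the square of an admissible function, so it has nonnegative pseudo-expectation.

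For the first matrix, $\pi_1=b/(k+b)$. Let $z_v$ indicate that $x_v=1$ and $v$ obeys $Q$. The identities $z_v^2=z_v$, and $z_uz_v=0$ on edges, hold exactly. Since $\deg z_v\le k+1$, we obtain a level-$D$ solution of value at least $\pi_1-2\epsilon$. For the second matrix, each node that obeys $Q$ meets $(k+b')/2$ cut edges. Let $\epsilon\to0$. ∎

## VI. Proof of Theorem 3

We first truncate the cumulants of the Markov field to a finite range. The resulting moment matrix is positive definite on trees (Lemma 1). On $\Gamma$, it is positive up to an error described by vectors with very small entries (Lemma 2). We then remove that error by moving the cumulants randomly along these vectors.

Assume $\epsilon\le1$, and enlarge $D$ so that every ball of radius $r$ has at most $D$ vertices. The parameters are fixed in the order $\eta,R,L,\sigma,\delta,\ell$. Constants may depend on the data of the theorem and on parameters already fixed, but never on the graph.

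### A. Cumulants and Wick polynomials

Let $\phi_v$ be a column vector whose entries form an orthonormal basis of the mean-zero functions in $L^2(p_v)$. These functions are bounded by $\sqrt\Delta$. An *index* $\alpha$ consists of a set $\operatorname{supp}\alpha\subset V$, of size $|\alpha|$, and one entry of $\phi_v$ for each $v$ in that set. Let $\phi_\alpha$ be the product of these entries. Distances and diameters of indices refer to their supports. We write $\alpha\sqcup\beta$ for the union of indices with disjoint supports, and identify $f=\sum_\alpha f(\alpha)\phi_\alpha$ with its coefficient vector.

For real vectors $a,a'$ on the set of indices, define
$$(a*a')(\alpha)=\sum_{\alpha=\beta\sqcup\gamma}a(\beta)a'(\gamma),\qquad(\partial_af)(\beta)=\sum_{\alpha\text{ disjoint from }\beta}a(\alpha)f(\alpha\sqcup\beta).$$
The product $*$ is commutative and associative, and $\partial_a\partial_{a'}=\partial_{a*a'}$. If $a(\emptyset)=0$, then $a$ is nilpotent and $\partial_a$ lowers the degree. Exponentials and logarithms below are taken with respect to $*$, and are finite sums.

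Given *cumulants* $\kappa$ with $\kappa(\emptyset)=0$, define a functional, its Wick polynomials and its moment matrix by
$$\mathbb E_\kappa f=(\partial_{\exp\kappa}f)(\emptyset),\qquad\phi^\kappa_\alpha=\partial_{\exp(-\kappa)}\phi_\alpha,\qquad M_\kappa(\alpha,\beta)=\mathbb E_\kappa[\phi^\kappa_\alpha\phi^\kappa_\beta].$$
The matrix is indexed by $|\alpha|,|\beta|\le D$. We have $\mathbb E_\kappa1=1$, and $\mathbb E_\kappa\phi_\alpha^\kappa=0$ for $\alpha\ne\emptyset$. If $\deg f\le D$, then
$$f=\sum_\alpha\mathbf c(\alpha)\phi^\kappa_\alpha,\qquad\mathbb E_\kappa f^2=\langle\mathbf c,M_\kappa\mathbf c\rangle,\qquad\text{where }\mathbf c=\partial_{\exp\kappa}f.\tag{6}$$
Each entry $M_\kappa(\alpha,\beta)$ is a polynomial, with bounded degree and coefficients, in the values of $\kappa$ on indices supported in $\operatorname{supp}\alpha\cup\operatorname{supp}\beta$.

**Fact 2.** *Let $U_1,\dots,U_k$ be disjoint. Suppose that $\kappa$ vanishes on every index supported in their union that meets two of them. Then $\mathbb E_\kappa$ factorizes on products of functions of the separate sets $U_i$. For $\alpha,\beta$ supported in the union,*
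$$\phi_\alpha^\kappa=\prod_i\phi^\kappa_{\alpha|U_i},\qquad M_\kappa(\alpha,\beta)=\prod_iM_\kappa(\alpha|U_i,\beta|U_i).$$
*In particular, the entry is zero if some $U_i$ meets exactly one of the two supports.*

*Proof:* On the union, $\kappa$ is the sum of its restrictions to the sets $U_i$. Hence $\exp(\pm\kappa)$ is the product of the corresponding exponentials. ∎

Say that $\kappa$ has *range $R$* if it vanishes on indices of diameter greater than $R$. In that case, join the points of $\operatorname{supp}\alpha\cup\operatorname{supp}\beta$ that are within distance $R$, and apply Fact 2 to the components. This gives
$$M_\kappa(\alpha,\beta)\ne0\ \Longrightarrow\ \text{each point of either support is within }2DR\text{ of the other support}.\tag{7}$$
So each row has boundedly many nonzero entries.

### B. Truncating the cumulants

Put $\eta=\epsilon/(8D)$. We add two kinds of noise. First replace each $p_{uv}$ by $(1-\eta)p_{uv}+\eta\,p_u\otimes p_v$, and call the resulting Markov field on a subtree the *damped field*. Then resample each coordinate independently from $p_v$ with probability $\eta$, and call the final law $\nu$. An evident coupling gives
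$$|\nu(h_v)-\mu(h_v)|\le4D\eta=\epsilon/2.\tag{8}$$

Let $C_{uv}=\mathbb E[\phi_u\phi_v^\top]$ in the damped field, and let $\rho(u,v)$ be its Frobenius norm. These matrices multiply along paths, so $\rho(u,v)^2=(1-\eta)^{2j}\chi^2(u,v)$ at distance $j$. By (4), there is a constant $K_0$, independent of $\ell$, such that
$$\sum_{u:\,\mathrm{dist}(u,v)=j}\rho(u,v)^2\le K_0(1-\eta)^j\qquad(1\le j\le2\ell).\tag{9}$$

On a ball of radius $\ell$, let $\kappa^\infty$ be the logarithm of the vector $\alpha\mapsto\nu(\phi_\alpha)$. Its value at $\alpha$ does not depend on the ball containing $\alpha$. For $R\le\ell$, define on all of $\Gamma$
$$\kappa^R(\alpha)=\begin{cases}\kappa^\infty(\alpha),&|\alpha|\le2D\text{ and }\operatorname{diam}\alpha\le R,\\0,&\text{otherwise}.\end{cases}$$
Its entries are bounded. If $R\ge2r$, then $\mathbb E_{\kappa^R}h_v=\nu(h_v)$.

**Lemma 1.** *There are constants $c_0\in(0,1]$ and $R\ge2r$, independent of $\ell$, with the following property. If $\ell\ge R$, the principal submatrix of $M_{\kappa^R}$ on the indices supported in any ball of radius $\ell$ is at least $c_0I$.*

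*Proof:* See Appendix A. ∎

Fix this $R$ and put $M=M_{\kappa^R}$.

**Lemma 2.** *There are constants $c_1>0$ and $L\ge R$ such that, for every $\delta>0$ and all sufficiently large $\ell$, there is a finite family of vectors $a_j$ with these properties:*

*(i) each $a_j$ is supported on indices with $1\le|\alpha|\le D$ and diameter at most $L$, all lying in one ball of radius $\ell$;*

*(ii) $\sum_ja_j(\alpha)^2\le\delta^2$ for every $\alpha$;*

*(iii) for every $\mathbf c$ supported on indices of size at most $D$,*
$$\langle\mathbf c,M\mathbf c\rangle\ge c_1\|\mathbf c\|^2-\sum_j\|\partial_{a_j}\mathbf c\|^2.$$

*Proof:* See Appendix B. ∎

### C. Restoring positivity

Let $\xi_j$ be independent standard Gaussians. Put $\sigma^2=4D/c_1$, and define
$$g=\sigma\sum_j\xi_ja_j,\qquad\tilde{\mathbb E}f=\mathbb E_\xi\,\mathbb E_{\kappa^R+g}f.$$
The Gaussian moment formula shows that
$$\tilde{\mathbb E}=\mathbb E_{\kappa^*},\qquad\kappa^*=\kappa^R+\frac{\sigma^2}2\sum_ja_j*a_j.\tag{10}$$
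We use two facts about a polynomial $F(\xi)$ of degree at most $D$:
$$\mathbb E|\nabla F|^2\le D\,\mathbb EF^2,\qquad\|F\|_4\le3^{D/2}\|F\|_2.\tag{11}$$
The first follows from the Hermite expansion. The second is Gaussian hypercontractivity [27, Ch. 5]. Neither depends on the number of variables.

Fix $f$ with $\deg f\le D$, and let $\mathbf c=\partial_{\exp(\kappa^R+g)}f$. Each $\partial_{a_j}$ lowers the degree, so the coordinates of $\mathbf c$ are polynomials in $\xi$ of degree at most $D$. Moreover,
$$\frac{\partial\mathbf c}{\partial\xi_j}=\sigma\,\partial_{a_j}\mathbf c.$$
The error term in Lemma 2 is therefore a squared gradient, and (11) gives
$$\sum_j\mathbb E\|\partial_{a_j}\mathbf c\|^2\le\frac D{\sigma^2}\mathbb E\|\mathbf c\|^2=\frac{c_1}4\mathbb E\|\mathbf c\|^2.\tag{12}$$

It remains to control $H=M_{\kappa^R+g}-M$. Both cumulant vectors have range $L$. By (7), $H$ is supported on a deterministic symmetric pattern with at most $N_1$ entries per row. Each entry is a polynomial in boundedly many values $g(\gamma)$, with bounded degree and coefficients and no constant term. Each $g(\gamma)$ is a centered Gaussian of variance at most $\sigma^2\delta^2$. Hence $\|H(\alpha,\beta)\|_2\le C_1\delta$ for $\delta\le1$. The constants $N_1$ and $C_1$ do not depend on $\delta$ or $\ell$.

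By Hölder's inequality and (11),
$$|\mathbb E\langle\mathbf c,H\mathbf c\rangle|\le\sum_{\alpha,\beta}\|H(\alpha,\beta)\|_2\,\|\mathbf c(\alpha)\|_4\,\|\mathbf c(\beta)\|_4\le3^DN_1C_1\delta\;\mathbb E\|\mathbf c\|^2.$$
Choose $\delta$ so that $3^DN_1C_1\delta\le c_1/4$. Combining this with (6), Lemma 2 and (12), we obtain
$$\tilde{\mathbb E}f^2\ge\frac{c_1}2\mathbb E\|\mathbf c\|^2\ge\frac{c_1}2\|\mathbb E\mathbf c\|^2=\frac{c_1}2\|\partial_{\exp\kappa^*}f\|^2.\tag{13}$$
Thus $\tilde{\mathbb E}$ is a level-$D$ pseudo-expectation.

### D. Proof of (a) and (b)

The difference $\mathbb E_{\kappa^R+g}h_v-\nu(h_v)$ is again a polynomial in boundedly many values of $g$, with no constant term. Its mean is $O(\delta)$, uniformly in $\ell$. After decreasing $\delta$, part (a) follows from (8). Now fix $\ell$ as required by Lemma 2.

By (10) and Lemma 2, $\kappa^*$ has bounded entries and range $2\ell$. By (6) and (13), part (b) follows if the matrix with entries
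$$\sum_v\tilde{\mathbb E}\big[(h_v-\tilde{\mathbb E}h_v)\,\phi_\alpha^{\kappa^*}\phi_\beta^{\kappa^*}\big]$$
has norm $O(|V|^{1/2})$.

Each summand is bounded. Join the points of $B(v,r)\cup\operatorname{supp}\alpha\cup\operatorname{supp}\beta$ that are within distance $2\ell$. The components have bounded diameter. By Fact 2, the summand vanishes unless the component containing the ball meets at least one support, and every other component meets both.

Consider the summands in which the ball's component meets $\operatorname{supp}\alpha$. Given $\alpha$, there are $O(1)$ choices of $(v,\beta)$. Given $\beta$, there are $O(|V|)$ choices of $(v,\alpha)$. The Schur test gives norm $O(|V|^{1/2})$. In all remaining summands the ball's component meets $\operatorname{supp}\beta$, and the same argument applies with the roles exchanged. ∎

## VII. Conclusion

We have shown that no fixed level of SoS refutes planted local statistics at or below the KS threshold, in any balanced block model on graphs or hypergraphs. The proof uses only local tree structure and the decay of squared correlations.

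Three questions remain. First, the girth needed in Theorem 3 grows very quickly with $D$. On random instances, we expect Theorem 1 to hold for $\tau<1$ up to a level proportional to $n$, as it does for parity. Second, our construction adds a little noise, so it does not produce exact proper colorings. Third, Theorem 1 concerns refutation. It is open whether the optimal SoS value of every local objective has the same limit in the planted and null models below the threshold.

## Appendix: Proofs of Lemmas

### A. Proof of Lemma 1

Fix a ball $T$ of radius $\ell$. All indices in this proof are supported in $T$. Write $M^\infty=M_{\kappa^\infty}$ and $M^R=M_{\kappa^R}$. Since $T$ is a tree, $M^\infty$ is a Gram matrix under the probability law $\nu$. We show that, uniformly in $T$ and $\ell$,
$$\|M^\infty\|\le C,\qquad\|M^R-M^\infty\|\to0\ \text{ as }R\to\infty,\qquad M^\infty\succeq2c_0I.\tag{14}$$
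The lemma follows by taking $R$ large. Here $C$ denotes constants independent of $R$ and $\ell$.

*1) Connected kernels:* A *skeleton* is a nonempty set $S$ of vertices that contains every branch point of the subtree $\langle S\rangle$ it spans. Its points cut $\langle S\rangle$ into paths, called *links*. Its *length* is the number of edges of $\langle S\rangle$. Put $\rho(S)=\prod_{\text{links }uv}\rho(u,v)$. For every vertex $t$ and every $s\ge0$,
$$\sum_{\substack{S:\ |S|\le4D,\ t\in\langle S\rangle\\ \text{length }s}}\rho(S)^2\le C(s+1)^{4D}(1-\eta)^s.\tag{15}$$
To see this, add $t$ to $S$. The map is at most two-to-one, and it does not decrease $\rho(S)$ because the Frobenius norm is submultiplicative. There are boundedly many rooted tree shapes for the links, and at most $(s+1)^{4D}$ choices for their lengths. For each choice, sum over the positions of the points, starting from the leaves and using (9).

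For nonempty indices of size at most $D$, let $K_s(\alpha,\beta)$ be the largest $\rho(S)$ among skeletons of length $s$ and size at most $4D$ that contain both supports. Set it to zero if there is no such skeleton.

Root $T$, and choose a point $v_\alpha$ in each support. Split $K_s$ into $(s+1)^2$ matrices according to the distances from $v_\alpha$ and $v_\beta$ to their lowest common ancestor $t$. Once these distances are fixed, $t$ is determined by $\alpha$ alone and by $\beta$ alone. Each of the matrices is therefore a direct sum of blocks indexed by $t$.

A skeleton contributing to block $t$ has $t\in\langle S\rangle$, and it contains the supports of boundedly many pairs $(\alpha,\beta)$. So (15) bounds the squared Frobenius norm of each block, up to a constant. We conclude that
$$\|K_s\|\le C(s+1)^{2D+2}(1-\eta)^{s/2}.\tag{16}$$

*2) Bounding the entries:* Both moment matrices have entry $1$ at $(\emptyset,\emptyset)$ and zeros elsewhere in that row and column. Fix nonempty $\alpha,\beta$, and let $U$ be the union of their supports. Adding the branch points of $\langle U\rangle$ gives a skeleton $S_0$ with at most $4D$ points. With respect to $\prod_{v\in S_0}p_v$, the damped field on $S_0$ has density
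$$\prod_{\text{links }uv}\big(1+\phi_u^\top C_{uv}\phi_v\big).$$
Resampling multiplies the moment of $\phi_\gamma$ by $(1-\eta)^{|\gamma|}$.

Regard the entries of the matrices $C_{uv}$ as indeterminates, keeping all distances fixed. Then $M^\infty(\alpha,\beta)$ and $(M^R-M^\infty)(\alpha,\beta)$ are polynomials in boundedly many variables, with bounded degrees and coefficients.

Take a monomial with nonzero coefficient in either polynomial, and let $F$ be the set of links whose variables occur in it. Set $C_{uv}=0$ on all other links. The monomial survives, so the polynomial remains nonzero. The density now factorizes over the components of $(S_0,F)$, and each factor integrates to one. Hence $\kappa^\infty$ and $\kappa^R$ vanish on indices that meet two components.

By Fact 2, every component that meets $U$ must meet both supports. In the case of $M^R-M^\infty$, one such component must also have length greater than $R$. Otherwise the two cumulant vectors would agree on all indices supported in $U$.

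Each component is a skeleton. The actual entries of $C_{uv}$ are bounded in absolute value by both $1$ and $\rho(u,v)$. Thus the monomial is at most $\prod_i\rho(S_i)$ in absolute value, where $S_i$ ranges over the components meeting $U$. It follows that
$$|M^\infty(\alpha,\beta)|\le C\sum_{k=1}^D\ \sum_{s_1,\dots,s_k\ge0}\ \sum_{\substack{\alpha=\alpha_1\sqcup\dots\sqcup\alpha_k\\ \beta=\beta_1\sqcup\dots\sqcup\beta_k}}\ \prod_{i=1}^kK_{s_i}(\alpha_i,\beta_i),$$
where all parts are nonempty. The same bound holds for $M^R-M^\infty$, restricted to $\max_is_i>R$.

The innermost sum is an entry of $J_k^\top(K_{s_1}\otimes\dots\otimes K_{s_k})J_k$. Here $J_k$ sends the unit vector $e_\alpha$ to the sum of $e_{\alpha_1}\otimes\dots\otimes e_{\alpha_k}$ over its ordered decompositions. Distinct indices have orthogonal images, so $\|J_k\|^2\le k^D$. Since (16) is summable in $s$, the first two claims of (14) follow.

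*3) The lower bound:* Let $f=\sum_{|\alpha|\le k}\mathbf c(\alpha)\phi_\alpha^{\kappa^\infty}$ with $k\le D$. Condition on the damped field. The resampled coordinates are then independent, and the law at $v$ is at least $\eta p_v$. So the conditional covariance matrix of $\phi_v$ is at least $\eta I$.

Expand $f$ in products of the conditionally centered basis functions. Terms with different supports are orthogonal. Wick ordering and centering change only terms of lower degree, so the coefficients of degree $k$ are still $\mathbf c(\alpha)$. Therefore
$$\nu(f^2)\ge\eta^k\sum_{|\alpha|=k}\mathbf c(\alpha)^2.$$
Because $\|M^\infty\|\le C$, the part $\sum_{|\alpha|=k}\mathbf c(\alpha)\phi^{\kappa^\infty}_\alpha$ has $L^2(\nu)$-norm at most $C\nu(f^2)^{1/2}$. Subtract it and repeat with $k-1$. After at most $D+1$ steps we get $\|\mathbf c\|^2\le C\nu(f^2)$, which is the last claim of (14). ∎

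### B. Proof of Lemma 2

Put $R'=2DR$ and $c_2=(c_0/2)^D$. By (7), the absolute row sums of $M$ are bounded by a constant $K\ge1$.

*1) Choosing a scale:* Choose an integer $J$ with $(K+1)D^2/J\le c_2/4$. Put $L_i=3^iR'$ for $i\in[J]$, and $L=L_J$. Call an index *$i$-split* if no two of its points are at a distance in $(L_i,3L_i]$. Let $\Pi_i$ be the coordinate projection onto these indices.

The intervals are disjoint, so each index fails to be $i$-split for at most $\binom D2$ values of $i$. By the Schur test,
$$\Big\|M-\frac1J\sum_i\Pi_iM\Pi_i\Big\|\le\frac{KD^2}J,\qquad\frac1J\sum_i\|\Pi_i\mathbf c\|^2\ge\Big(1-\frac{D^2}J\Big)\|\mathbf c\|^2.\tag{17}$$

*2) The tensor structure:* Fix $i$. An $i$-split index decomposes uniquely into *clusters* of diameter at most $L_i$, at mutual distances greater than $3L_i$. Let $\mathcal C$ be the set of nonempty indices of size at most $D$ and diameter at most $L_i$. Let $A$ be the principal submatrix of $M$ on $\mathcal C$.

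Suppose that $\alpha$ and $\beta$ are $i$-split, with clusters $\alpha_1,\dots,\alpha_k$ and $\beta_1,\dots,\beta_{k'}$. We claim that
$$M(\alpha,\beta)=\mathbb I\{k=k'\}\sum_{\omega}\prod_{j=1}^kA(\alpha_j,\beta_{\omega(j)}),\tag{18}$$
where $\omega$ ranges over permutations of $[k]$.

Say that $\alpha_j$ and $\beta_{j'}$ *touch* if their distance is at most $R'$. A cluster touches at most one cluster on the other side, since $L_i+2R'\le3L_i$. If some cluster touches none, both sides of (18) vanish by (7). Otherwise touching is a perfect matching, and no other permutation contributes. Different matched pairs are more than $R$ apart, so Fact 2 gives (18).

Define an isometry on the span of the $i$-split indices by
$$\iota e_\alpha=(k!)^{-1/2}\sum_\omega e_{\alpha_{\omega(1)}}\otimes\dots\otimes e_{\alpha_{\omega(k)}}.$$
Then (18) says that $M$, restricted to these indices, equals $\iota^\top\big(\bigoplus_{k=0}^DA^{\otimes k}\big)\iota$.

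*3) Isolating the low eigenvalues:* For an integer $t$, put
$$F_t(z)=(K^D+1)^{1/2}\Big(\frac{K-z}{K-c_0/2}\Big)^t,\qquad P=F_t(A).$$
For $k\le D$ and $z_1,\dots,z_k\in[-K,K]$, we have
$$\prod_jz_j+\sum_jF_t(z_j)^2\ge c_2.$$
Indeed, either every $z_j$ is at least $c_0/2$, or one of the squares is at least $K^D+1$. Diagonalizing $A$, we get $A^{\otimes k}\succeq c_2I-\sum_jP_{(j)}^2$, where $P_{(j)}$ acts on the $j$th factor.

Apply this to the symmetric tensors that make up $\iota\Pi_i\mathbf c$. The $k$ terms are equal, and the other $k-1$ clusters have $(k-1)!$ orderings. These factors cancel the normalization $1/k!$, giving
$$\langle\Pi_i\mathbf c,M\Pi_i\mathbf c\rangle\ge c_2\|\Pi_i\mathbf c\|^2-\sum_{\gamma\in\mathcal C}\ \sum_{\beta\ i\text{-split}}\Bigg(\sum_{\substack{\alpha\in\mathcal C\\ \mathrm{dist}(\alpha,\beta)>3L_i}}P(\gamma,\alpha)\,\mathbf c(\alpha\sqcup\beta)\Bigg)^2.\tag{19}$$
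Here $\beta$ may be empty, in which case the distance is infinite. The vector $\mathbf c$ is zero on indices of size greater than $D$.

*4) The columns of $P$ are small:* Suppose that $\ell\ge L+tR'$, and fix $\alpha\in\mathcal C$. By (7), the vectors $A^je_\alpha$ with $j\le t$ involve only indices in a ball of radius $\ell$ around a point of $\alpha$. So $Pe_\alpha$ can be computed from the principal submatrix of $A$ on that ball. By Lemma 1, this submatrix has spectrum in $[c_0,K]$. Hence
$$\|Pe_\alpha\|\le\delta_t:=F_t(c_0),\qquad\delta_t\to0\ \text{ as }t\to\infty.\tag{20}$$

Let $P_\gamma$ be row $\gamma$ of $P$, extended by zero outside $\mathcal C$. Since $P$ is symmetric, this row also lies in one ball of radius $\ell$.

The inner sum in (19) differs from $(\partial_{P_\gamma}\mathbf c)(\beta)$ only by the terms with $1\le\mathrm{dist}(\alpha,\beta)\le3L_i$. Their number is at most a constant $N_2$ that does not depend on $t$. Each index has at most $2^D$ decompositions $\alpha\sqcup\beta$. By Cauchy–Schwarz and (20), the quantity subtracted in (19) is therefore at most
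$$2\sum_{\gamma\in\mathcal C}\|\partial_{P_\gamma}\mathbf c\|^2+2^{D+1}N_2\,\delta_t^2\,\|\mathbf c\|^2.$$

Choose $t$ so that $2\delta_t^2\le\delta^2$ and $2^{D+1}N_2\delta_t^2\le c_2/4$. Let the family $(a_j)$ consist of the vectors $\sqrt{2/J}\,P_\gamma$, over all scales $i$ and all $\gamma$. Property (i) holds by construction, and (ii) follows from (20). Averaging (19) over $i$ and using (17) gives (iii) with $c_1=c_2/2$. ∎
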